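\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amsfonts,amssymb,mathtools,mathrsfs}
\usepackage[a4paper, left=3.2cm, right=3.2cm, top=3.5cm, bottom=3.5cm]{geometry}
\usepackage[colorlinks,breaklinks,urlcolor=blue,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
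\newcommand{\fg}{\mathfrak{g}}
\newcommand{\sE}{\mathsf{E}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title[Transport noise and universality at large scales]{Transport noise and universality at large scales for the Navier-Stokes equations with additive noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Navier-Stokes equations, Transport noise, Closure problem, Ensemble controllability.}

\begin{document}

\begin{abstract}
We study the Navier-Stokes equations on the torus in dimension $d=2,3$, at fixed viscosity, forced only by an additive Gaussian noise which is white in time, has time-periodic covariance, and acts on finitely many, arbitrarily high wavenumbers.
We prove that, along a sequence of such noises not depending on the initial datum, the solutions converge to solutions of the Navier-Stokes equations with any prescribed transport noise and It\=o-Stokes drift. The equation is not split into a slow and a fast part, and no damping is added.
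More generally, every adapted dynamics depending continuously on the initial datum is a limit of this kind.
The convergence is uniform in time, in spaces of regularity $-\beta$ for every $\beta>1/2$. On the H\"older scale this is sharp: for $\beta<1/2$ neither multiplicative noise nor eddy viscosity can emerge.
\end{abstract}

\maketitle

\section{Introduction}
Fix a time horizon $T>0$, a viscosity $\nu>0$ and a dimension $d\in\{2,3\}$. This paper concerns the incompressible Navier-Stokes equations on the torus with additive noise,
\begin{align} \label{eq:NS}
du_t = Au_t\,dt + b(u_t,u_t)\,dt + \sum_{j=1}^m g_j(t)\,dW^j_t .
\end{align}
Here $A=\nu\Delta$, $b(u,v)=-\Pi(u\cdot\nabla)v$ with $\Pi$ the Leray projector, the $W^j$ are independent Brownian motions, and the $g_j(t)$ are deterministic divergence-free trigonometric polynomials.
We ask what is left of the noise at large scales when the $g_j$ are supported on higher and higher wavenumbers. The answer adopted in much of stochastic fluid dynamics is an equation with transport noise and an It\=o-Stokes drift $r$:
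\begin{align} \label{eq:transport}
du_t = Au_t\,dt + b(u_t,u_t)\,dt + b(r,u_t)\,dt + \sum_{k\geq1} b(\sigma_k,u_t)\circ dW^k_t .
\end{align}

Our results can be summarised as follows (the precise statements are Theorems \ref{thm:transport}, \ref{thm:main} and \ref{thm:rigidity}, respectively).
\begin{thm*}
\emph{i}) Given $(\sigma_k)_k$ and $r$, there are noises $g^n$, supported on wavenumbers $|\xi|>n$, such that for every $u_0\in H^1$ the solutions $u^n$ of \eqref{eq:NS} are tight and every accumulation point solves \eqref{eq:transport}. If $d=2$ the whole sequence converges in probability.

\emph{ii}) Let $\beta>1/2$. Every family of continuous adapted processes $U(u_0)$ starting from $u_0$, which depends continuously on $u_0$ in a ball of $H^1$, is a limit in probability of the solutions of \eqref{eq:NS}. The limit is uniform in time and in $u_0$, and holds in $H^{-\beta}$ or in the H\"older space $\cC^{-\beta}$, according to where $U$ takes its values.

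\emph{iii}) If $\beta<1/2$, two limits in $\cC^{-\beta}$ of solutions driven by the same noises solve, for a positive time, the Navier-Stokes equations with viscosity $\nu$ and one and the same force. In particular they carry no transport noise.
\end{thm*}

Equations such as \eqref{eq:transport} were obtained from randomised balance laws and variational principles in \cite{MiRo04,Me14,Ho15}. Their regularising properties \cite{FlLu21,Ag26} make it important to know whether they describe an actual fluid. Flandoli and Pappalettera \cite{FlPa22} in dimension two, and Debussche and Pappalettera \cite{DePa22} in dimension two and three, derived transport noise from additive noise by means of two-scale systems. The system of \cite{DePa22}, which is our starting point, reads
\begin{align} \label{eq:split}
\begin{cases}
du^\epsilon = Au^\epsilon dt + b(u^\epsilon+v^\epsilon,u^\epsilon)dt,\\
dv^\epsilon = Av^\epsilon dt + b(u^\epsilon+v^\epsilon,v^\epsilon)dt+\epsilon^{-1}Cv^\epsilon dt+\epsilon^{-1}Q^{1/2}dW,
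\end{cases}
\end{align}
and the accumulation points of $u^\epsilon$ solve \eqref{eq:transport}. The assumptions on the dissipation $C$ were relaxed in \cite{DeHo23}, and fractional noise was obtained in \cite{LiSo26}. In \cite{DeHo26,DeHuMe26} the fast advecting field is a prescribed stationary process.

In all these works the equation before the limit is already a model. The sum $u^\epsilon+v^\epsilon$ in \eqref{eq:split} does not solve a closed equation, because the friction acts on one summand only. Moreover, the form of the limit noise is decided by the splitting: $b(v^\epsilon,u^\epsilon)$ is assigned to the slow equation, and $b(u^\epsilon,v^\epsilon)$ to the damped one. To the best of our knowledge, part \emph{i}) is the first derivation of \eqref{eq:transport} from the Navier-Stokes equations themselves. It covers all the coefficients $\sigma_k$, $r$ obtained for these equations in \cite{DePa22}.

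Part \emph{ii}) shows that transport noise has no privileged position among the limits. Any Galerkin truncation of a closure model, with linear or nonlinear eddy viscosity, with Lie transport noise, or with memory, is exact in the limit for some small-scale Gaussian stirring. Thus the Navier-Stokes equations and infinite separation of scales alone do not select a closure. The essential point is that a single noise serves all initial data: the small scales do not just exert a force, but respond to the large scales according to a prescribed law. Part \emph{iii}) says how strong the fluctuations must be for this to happen. The threshold is a velocity of order $n^{1/2}$ at wavenumber $n$, at which the small-scale Reynolds number still tends to zero.

We point out what is not claimed. The noises are built for the purpose, and we do not assert that they resemble natural turbulence. Their intensity diverges, as in \eqref{eq:split}. Their covariance is periodic in time with vanishing period, and we do not know whether it can be taken constant. The endpoint $\beta=1/2$ and the optimal exponent on the Sobolev scale are left open.

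\subsection{The method}
The proof passes through an auxiliary equation containing a \emph{linear stress} $\Pi\dv(\alpha(t,x)u)$, in which the tensor $\alpha$ is regarded as a control.

\subsubsection*{From noise to stresses}
The mean Reynolds stress of modulated plane waves can imitate any force. This idea is familiar from the work of Shnirelman \cite{Sh97} and from convex integration \cite{DLSz13}, and we use it with Ornstein-Uhlenbeck amplitudes. The force so obtained sustains travelling waves of amplitude $n^{1/2}$ at an intermediate wavenumber $n$, whose Reynolds stress responds linearly to the large-scale velocity. This is the anisotropic kinetic alpha effect, found by Frisch, She and Sulem \cite{FrShSu87} through a formal expansion. We justify it for the nonlinear equation and for arbitrary $\alpha(t,x)$. Vanishing oscillations that leave a linear term behind also occur in support theorems for singular equations \cite{ChFr18}.

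\subsubsection*{From stresses to arbitrary maps}
The theory of Agrachev and Sarychev \cite{AgSa05,Shi06} steers one solution with a control depending on its datum. We need to move a compact set of data with one control, a problem treated for finite-dimensional systems in \cite{AgBaSa16}. The key observation is that the commutator of the linearised Euler operators around two shear flows is a nonzero \emph{compact} operator. Spectral projections turn it into an operator of rank one, a device known for Lie algebras of compact operators \cite{Wo77}, and further commutators produce every finite matrix. The nonlinearity then serves as a multiplication gate, in the spirit of the quadratic circuits of Tao \cite{Ta16}. As a result, every continuous map on a compact set is approximately a solution map (Theorem \ref{thm:control}).

\subsubsection*{From maps to stochastic dynamics}
Finitely many high modes, invisible in negative norms, store the time, the initial datum and finitely many functionals of the Brownian path. In each period they receive the new Brownian increment, and then one fixed continuous map updates both this memory and the large scales.

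\subsection{Structure of the paper}
Section \ref{sec:prelim} fixes the notation and defines the class of limit dynamics.
Section \ref{sec:control} proves the controllability theorem.
Section \ref{sec:stress} replaces the controls with small-scale noise.
Section \ref{sec:conv} contains the proofs of parts \emph{ii}) and \emph{i}), and Section \ref{sec:rigidity} that of part \emph{iii}).
The Appendix recalls the convergence of the Galerkin scheme for \eqref{eq:transport}.

\section{Preliminaries and assumptions} \label{sec:prelim}

\subsection{Spaces and operators}
Let $\mathbb{T}^d=(\R/2\pi\Z)^d$ with normalised measure, $\Z^d_0=\Z^d\setminus\{0\}$ and $e_\xi(x)=e^{i\xi\cdot x}$. The dot product is bilinear on $\CC^d$, and $P_\xi$ is the orthogonal projector on $\xi^\perp$. The symbol $\lesssim$ hides constants that do not depend on the parameters being varied.

We denote by $H^s$ the space of real, zero-mean, divergence-free fields with $\|u\|_{H^s}^2=\sum_\xi|\xi|^{2s}|\hat u(\xi)|^2<\infty$, and by $\langle\cdot,\cdot\rangle$ the scalar product of $H=H^0$. The projector on the modes $|\xi|\leq N$ is $\Pi_N$, its range is $E_N$, and $\cP=\bigcup_N E_N$. The closure of $\cP$ in the Besov space $B^s_{\infty,\infty}$ is $\cC^s$. We abbreviate
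\[
\cN(u)=Au+b(u,u).
\]

\subsubsection*{The space $\BB$}
Until Section \ref{sec:rigidity} we assume $\beta>1/2$, and $\BB$ stands for either $H^{-\beta}$ or $\cC^{-\beta}$. Since $2\beta+2>d$, the Cauchy-Schwarz inequality gives for every $\delta>0$
\begin{align} \label{eq:B}
\|u\|_\BB\lesssim\sum_\xi|\xi|^{-\beta}|\hat u(\xi)|\leq\delta\|u\|_{H^1}+C_\delta\|u\|_{H^{-1}}.
\end{align}

\subsubsection*{The operators $S_\alpha$}
For a tensor $\alpha=(\alpha_{ijl})$ whose entries are trigonometric polynomials, set
\[
S_\alpha u=\Pi\Big(\sum_{j,l}\partial_j(\alpha_{ijl}u_l)\Big)_{i=1,\dots,d}.
\]
We call $\alpha$ \emph{symmetric} if it is invariant under all permutations of the indices. For real symmetric $\alpha$ and any smooth $v$ we have $2\sum\int\alpha_{ijl}v_i\partial_jv_l=-\sum\int(\partial_j\alpha_{ijl})v_iv_l$. Applying this to the derivatives of $u$ yields
\begin{align} \label{eq:hyperbolic}
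|\langle S_\alpha u,u\rangle_{H^s}|\leq C_{\alpha,s}\|u\|_{H^s}^2,\qquad s\in\N.
\end{align}
Hence $S_\alpha$ generates a strongly continuous group on every $H^s$, $s\in\N$.

\subsection{Stochastic framework}
Let $W=(W^j)_{j\geq1}$ be independent Brownian motions on $(\Omega,\mathcal{F},\PP)$, and let $\{\mathcal{F}_t\}$ be their completed natural filtration. A \emph{noise} is a finite family $g=(g_1,\dots,g_m)$ of smooth deterministic functions from $\R$ to some $E_{N'}$. We say that it is \emph{supported above $N$} if $\Pi_Ng_j\equiv0$ for all $j$. Integrals of smooth functions against a continuous path $w$ are defined by integration by parts. For $w=W$ they agree almost surely with Wiener integrals.

\subsection{Notion of solution}
A \emph{control} is a pair $(\alpha,f)$ of smooth functions of time, with values in finite-dimensional spaces of real symmetric tensors and of elements of $\cP$, respectively. Given a noise $g$ and $w\in C([0,T],\R^m)$ we consider
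\begin{align} \label{eq:controlled}
dV_t=\big(\cN(V_t)+S_{\alpha(t)}V_t+f(t)\big)dt+\sum_{j=1}^m g_j(t)\,dw^j_t.
\end{align}
Equation \eqref{eq:NS} is the case $\alpha=0$, $f=0$, $w=(W^1,\dots,W^m)$. Subtracting $Z_t=\sum_j\int_0^tg_j\,dw^j$ turns \eqref{eq:controlled} into a Navier-Stokes system with lower order terms. We use the following classical facts on its strong solutions, see for instance \cite{Te95,RoRoSa16}.
\begin{itemize}
\item[(\textbf{S1})] For $s\in\{1,4\}$ and $V_0\in H^s$ there is a unique maximal solution $V\in C([0,\tau_*),H^s)\cap L^2_{loc}([0,\tau_*),H^{s+1})$. It is smooth in space for $t>0$, and continues as long as it is bounded in $H^1$. For each $t$, the set of data with $\tau_*>t$ is open in $H^s$, and on this set $V\in C([0,t],H^s)$ depends continuously on $V_0$.
\item[(\textbf{S2})] Let $\alpha=0$, $f=0$. For every $R$ there is $h_R>0$ such that, if $\|V_0\|_{H^1}\leq R$ and $\sup_t\|Z_t\|_{H^6}\leq1$, then $\tau_*>h_R$. Uniformly in such data, $V$ is bounded in $H^1$ on $[0,h_R]$ and in $H^5$ on $[t_0,h_R]$, for each $t_0>0$. Bounds on $\|V_0\|_{H^4}$ propagate to $[0,h_R]$.
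\item[(\textbf{S3})] Let $\alpha=0$. A mild solution with datum in $H^4$, continuous on $[0,t]\times\mathbb{T}^d$, is the strong solution on $[0,t]$.
\end{itemize}
Solutions of \eqref{eq:NS} are always meant in the sense of (S1), and we put $\|u_t-v\|_\BB=\infty$ for $t\geq\tau_*$ and every $v$.

\subsection{Large-scale models}
\begin{defn} \label{def:model}
Let $K$ be bounded in $H^1$ and closed in $H$, endowed with the topology of $H$, for which it is compact. A \emph{model} on $K$ is a family $\{U(u_0)\}_{u_0\in K}$ of processes such that:
\begin{itemize}
\item[(\textbf{M1})] $U(u_0)$ is $\{\mathcal{F}_t\}$-adapted, has paths in $C([0,T],\BB)$, and $U_0(u_0)=u_0$;
\item[(\textbf{M2})] the map $u_0\mapsto U(u_0)\in C([0,T],\BB)$ is continuous in probability.
\end{itemize}
\end{defn}

A model need not solve any equation or be Markovian. We first reduce it to a function of a finite-dimensional process
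\begin{align} \label{eq:memory}
y_t=\Big(1,\ t,\ \Pi_{N_0}u_0,\ w_t,\ \int_0^t\phi_1(s)w^{j_1}_sds,\ \dots,\ \int_0^t\phi_q(s)w^{j_q}_sds\Big)\in\R^D,
\end{align}
where $w\in C([0,T],\R^m)$, $w_0=0$ and $\phi_l\in C_c^\infty(0,T)$. Notice that
\begin{align} \label{eq:ode}
y_t=\ell(u_0)+\int_0^t\Theta(y_s)ds+Jw_t
\end{align}
for a continuous affine map $\ell:H\to\R^D$, a smooth vector field $\Theta$ and a matrix $J$.

\begin{lem} \label{lem:reduction}
For every model and every $\epsilon\in(0,1)$ there are a process of the form \eqref{eq:memory}, with $w=(W^1,\dots,W^m)$, and a continuous map $\Psi:\R^D\to E_{N_0}$ such that
\[
\sup_{u_0\in K}\PP\Big(\sup_{t\leq T}\|U_t(u_0)-\Psi(y_t)\|_\BB>\epsilon\Big)\leq\epsilon.
\]
In particular $\|u_0-\Psi(\ell(u_0))\|_\BB\leq\epsilon$ for every $u_0\in K$.
\end{lem}
\begin{proof}
By (M2) and compactness, $\sup_t\|U_t(u_0)\|_\BB$ is bounded in probability uniformly on $K$. Composing with the radial retraction on a large ball of $\BB$, we may assume that $U$ is bounded. Then $u_0\mapsto U(u_0)$ is uniformly continuous with values in $\mathbb{L}=L^1(\Omega,C([0,T],\BB))$, and it suffices to approximate in $\mathbb{L}$. Let $\delta>0$.

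Fix first $u_0$. Let $\lambda_l$ be the hat functions of a uniform grid $0=s_0<s_1<\dots$ of $[0,T]$, and put $s_{-1}=0$. If the grid is fine, $\sum_l\lambda_l(t)U_{s_{l-1}}$ is close to $U$ in $\mathbb{L}$. Up to null sets, $\mathcal{F}_s$ is generated by countably many variables $\int\phi(t) W^j_tdt$ with $\phi\in C_c^\infty(0,s)$. Therefore $U_{s_{l-1}}$ is a limit in $L^1(\Omega,\BB)$ of continuous functions of finitely many of these, with $s=s_{l-1}$, taking values in some $E_N$. On the support of $\lambda_l$ we have $t\geq s_{l-1}$, so there these variables are coordinates of $y_t$. This gives an approximation of $U(u_0)$ within $\delta$ which does not use the third entry of \eqref{eq:memory}.

Now let $\rho>0$ be such that $\|U(u)-U(u')\|_{\mathbb{L}}\leq\delta$ whenever $\|u-u'\|_H\leq4\rho$. Take a finite $\rho$-net $\{u^i\}$ of $K$, with corresponding approximations $\Psi^i$, and include in $y$ all the coordinates they use. Let $N_0$ be so large that every $\Psi^i$ maps into $E_{N_0}$ and $\|u-\Pi_{N_0}u\|_H\leq\rho$ on $K$. Choose continuous $\kappa_i\geq0$ on $E_{N_0}$, vanishing at distance $2\rho$ or more from $\Pi_{N_0}u^i$, with $\sum_i\kappa_i=1$ on $\Pi_{N_0}K$. Then $\sum_i\kappa_i(\Pi_{N_0}u_0)\Psi^i(y_t)$ is within $2\delta$ of $U(u_0)$ in $\mathbb{L}$, for every $u_0\in K$.
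\end{proof}

\section{Linear stresses and simultaneous controllability} \label{sec:control}

In this section $g=0$, and $\|\cdot\|$ and $\dist$ refer to $H^4$.

\subsection{Attainable deformations}
\begin{defn} \label{def:attainable}
A \emph{deformation} of a compact set $K\subset H^4$ is a continuous map $\Phi:[0,1]\times K\to H^4$ with $\Phi_0(u)=u$. It is \emph{attainable} if for every $\epsilon>0$ there are $\tau\in(0,\epsilon)$ and a control compactly supported in $(0,\tau)$ such that, for every $u\in K$, the solution of \eqref{eq:controlled} with $V_0=u$ exists on $[0,\tau]$ and
\[
\|V_\tau-\Phi_1(u)\|\leq\epsilon,\qquad\sup_{t\leq\tau}\dist\big(V_t,\Phi_{[0,1]}(u)\big)\leq\epsilon.
\]
We then say that the control has accuracy $\epsilon$.
\end{defn}

The goal of the section is the following result.
\begin{thm} \label{thm:control}
Let $K\subset H^4$ be compact and $F:K\to H^4$ continuous. Then the deformation $\Phi_\theta(u)=(1-\theta)u+\theta F(u)$ is attainable.
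\end{thm}

\begin{lem} \label{lem:rules}
\emph{i}) If $\Phi$ is an attainable deformation of $K$ and $\Phi'$ is an attainable deformation of $\Phi_1(K)$, then their concatenation is attainable.

\emph{ii}) A deformation $\Phi$ is attainable if there are attainable $\Phi^n$ such that $\Phi_1^n(u)\to\Phi_1(u)$ and $\dist(\Phi^n_\theta(u),\Phi_{[0,1]}(u))\to0$, uniformly in $u$ and $\theta$.

\emph{iii}) For real symmetric $\alpha$ and $e\in\cP$, the deformations $e^{\theta S_\alpha}u$ and $u+\theta e$ are attainable on every compact set.
\end{lem}
\begin{proof}
For \emph{i}), choose first a control for $\Phi'$ with accuracy $\epsilon/2$. By (S1) and compactness there is $\delta\in(0,\epsilon/2)$ such that, under this control, changing a datum in $\Phi_1(K)$ by at most $\delta$ changes the solution by at most $\epsilon/2$. Let it be preceded by a control for $\Phi$ with accuracy $\delta$. Part \emph{ii}) is immediate from the definition.

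For \emph{iii}), let $\rho\in C_c^\infty(0,\tau)$ be nonnegative with integral one, and $\theta(t)=\int_0^t\rho$. Use the control $(\rho\alpha,0)$ and compare $V$ with the smooth field $\tilde V_t=e^{\theta(t)S_\alpha}\Pi_Nu$. The difference $r=V-\tilde V$ solves $\partial_tr=\rho S_\alpha r+Ar+A\tilde V+b(V,V)$. By \eqref{eq:hyperbolic}, as long as $\|r\|\leq1$,
\[
\frac{d}{dt}\|r\|^2\leq C\rho\|r\|^2-2\nu\|r\|_{H^5}^2+C\|r\|_{H^5}\big(\|\tilde V\|_{H^5}+\|V\|^2\big)\leq C\rho\|r\|^2+C_N.
\]
Thus $\|r\|^2\leq e^C(\|u-\Pi_Nu\|^2+C_N\tau)$, which is uniformly small on a compact set if we take first $N$ large and then $\tau$ small. For translations use the control $(0,\rho e)$ and $\tilde V_t=\Pi_Nu+\theta(t)e$.
\end{proof}

\subsection{Linear maps}
We call the generator $X$ of a strongly continuous group on $H^4$ attainable if $\theta\mapsto e^{\theta tX}$ is attainable on every compact set, for every $t\in\R$. Let $\fg$ be the set of \emph{bounded} attainable operators.

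\begin{lem} \label{lem:lie}
The set $\fg$ is a norm-closed real Lie algebra. Moreover, let each of $X,Y$ be either some $S_\alpha$ with $\alpha$ real and symmetric, or an element of $\fg$ bounded on every $H^s$. If $[X,Y]$ extends to a bounded operator on $H^4$, then $[X,Y]\in\fg$.
\end{lem}
\begin{proof}
Closedness follows from Lemma \ref{lem:rules}\,\emph{ii}). Let $X,Y$ be attainable, and let $G_n$ be a product of at most four factors $e^{tX}$, $e^{tY}$ with $|t|\leq n^{-1/2}$. Suppose that $n(G_n-I)$ is bounded and converges strongly to $Z$. We claim that $\theta\mapsto e^{\theta Z}$ is attainable on every compact $K$. Indeed $\|G_n^j\|\lesssim1$ for $j\leq n$, and
\[
G_n^j-e^{jZ/n}=\sum_{i<j}G_n^{j-1-i}\,(G_n-e^{Z/n})\,e^{iZ/n}.
\]
Since $n(G_n-e^{Z/n})\to0$ uniformly on the compact set $\{e^{\theta Z}u:\theta\in[0,1],u\in K\}$, we get $G_n^ju-e^{jZ/n}u\to0$ uniformly in $j\leq n$ and $u\in K$. The partial products within one $G_n$ are bounded and tend strongly to $I$. The claim then follows from Lemma \ref{lem:rules}\,\emph{i})--\emph{ii}).

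For bounded $X,Y$, the choice $G_n=e^{X/n}e^{Y/n}$ gives $Z=X+Y$. For the commutator take $G_n=e^{\delta X}e^{\delta Y}e^{-\delta X}e^{-\delta Y}$ with $\delta=n^{-1/2}$. Applying Duhamel's formula twice, on smooth fields if $X$ or $Y$ is unbounded, we find
\[
G_n-I=\int_0^\delta\!\!\int_0^\delta e^{(\delta-t)Y}e^{(\delta-s)X}\,[X,Y]\,e^{sX}e^{tY}e^{-\delta X}e^{-\delta Y}\,ds\,dt.
\]
When $[X,Y]$ is bounded, $n(G_n-I)$ is thus bounded and converges strongly to $[X,Y]$. Real multiples are obtained by rescaling $X$ and $Y$.
\end{proof}

An operator $X$ with $X=\Pi_NX\Pi_N$ for some $N$ will be called a \emph{finite matrix}.

\begin{prop} \label{prop:matrices}
Every finite matrix belongs to $\fg$.
\end{prop}
\begin{proof}
We complexify the spaces and work in the closed Lie algebra $\fg_\CC=\fg+i\fg$, whose real elements form $\fg$. Let $V_\xi=\{v\in\CC^d:v\cdot\xi=0\}$. For $w\in V_\xi$ and $v\in V_\zeta$ define
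\[
\sE(w,\xi;v,\zeta)u=(v\cdot\hat u(\zeta))\,w\,e_\xi .
\]
We have to show that all these operators lie in $\fg_\CC$, and it is enough to consider real $v,w$. For a constant real symmetric tensor $\alpha$, seen as a trilinear form, we say that $S=S_{\alpha e_k}$ has \emph{degree} $k$. It acts by
\begin{align} \label{eq:entries}
S(ve_\xi)=iP_\eta\,\alpha(\cdot,\eta,v)\,e_\eta,\qquad\eta=\xi+k,
\end{align}
the result being zero if $\eta=0$. By Lemma \ref{lem:lie}, applied to real and imaginary parts, $[S,X]\in\fg_\CC$ for every finite matrix $X\in\fg_\CC$. For $\alpha=z\otimes z\otimes z$ we have
\begin{align} \label{eq:cubic}
\alpha(v_1,v_2,v_3)=(z\cdot v_1)(z\cdot v_2)(z\cdot v_3),
\end{align}
which is a nonzero polynomial in $z$ when all $v_i\neq0$. By duality, for nonzero real $v_2,v_3$,
\begin{align} \label{eq:onto}
\alpha\mapsto P_\xi\,\alpha(\cdot,v_2,v_3)\quad\text{maps onto }\xi^\perp\subset\R^d.
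\end{align}

\emph{Step 1: a compact element.}
Let $k,a$ be the first two vectors of the canonical basis. Put $\sigma=ae_{\pm k}$, $\alpha^\pm_{ijl}=\sigma_i\delta_{jl}+\sigma_j\delta_{il}+\sigma_l\delta_{ij}$ and $B_\pm=-iS_{\alpha^\pm}$. Then $B_\pm$ maps $v\in V_\xi$ to
\[
B_\pm v=P_{\xi\pm k}(\xi_2v\pm v_1a)\in V_{\xi\pm k}.
\]
The operator $M=[B_-,B_+]=-2i[S_{\mathrm{Re}\,\alpha^+},S_{\mathrm{Im}\,\alpha^+}]$ is a Fourier multiplier, given by real matrices $M(\xi)$ on $V_\xi$. If $\xi$ is parallel to $k$ then $\xi_2=v_1=0$, so $M(\xi)=0$. Otherwise, using $(\xi\pm k)\cdot(\xi_2v\pm v_1a)=\pm2\xi_2v_1$, we compute
\[
(B_\pm v)_1=\xi_2\,\gamma_\pm(\xi)\,v_1,\qquad\gamma_\pm(\xi)=\frac{|\xi|^2-1}{|\xi\pm k|^2}.
\]
Hence $(M(\xi)v)_1=\mu(\xi)v_1$, where
\[
\mu(\xi)=\xi_2^2\Big(1-\frac1{|\xi|^2}\Big)\Big(\frac1{|\xi-k|^2}-\frac1{|\xi+k|^2}\Big),
\]
and we set $\mu=0$ on the multiples of $k$. If $d=2$ this means $M(\xi)=\mu(\xi)$. If $d=3$, let $\mathbf{n}$ be a unit vector orthogonal to $k$ and $\xi$. Then $\mathbf{n}\cdot B_\pm v=\xi_2\,\mathbf{n}\cdot v\pm\mathbf{n}_2v_1$, and therefore
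\[
\mathbf{n}\cdot M(\xi)v=\xi_2\,\mathbf{n}_2\,\big(2-\gamma_+(\xi)-\gamma_-(\xi)\big)v_1,\qquad 2-\gamma_+-\gamma_-=O(|\xi|^{-2}).
\]
In an orthonormal basis $(\mathbf{t},\mathbf{n})$ of $\xi^\perp$ we have $\mathbf{t}_1\neq0=\mathbf{n}_1$, so that $M(\xi)\mathbf{n}=0$ and $M(\xi)\mathbf{t}=\mu(\xi)\mathbf{t}+O(|\xi|^{-1})\mathbf{n}$. In both dimensions
\begin{align} \label{eq:M}
|M(\xi)|\lesssim|\xi|^{-1},\qquad\operatorname{rank}M(\xi)\leq1,\qquad M(\xi)^2=\mu(\xi)M(\xi).
\end{align}
Since $M$ gains one derivative, Lemma \ref{lem:lie} gives $M\in\fg_\CC$, and then $[M,S]\in\fg_\CC$ for every $S$ as in \eqref{eq:entries}.

\emph{Step 2: an element of rank one.}
The function $\mu$ is odd, tends to zero at infinity, and $\mu(k+a)=2/5$. It therefore attains a maximum $\mu_*>0$ on a finite set, and its other values stay below some $\mu'\in(0,\mu_*)$. Let $Q_\pm$ be the multiplier equal to $M(\xi)/\mu(\xi)$ where $\mu(\xi)=\pm\mu_*$, and to zero elsewhere. By \eqref{eq:M}, $e^{tM(\xi)}=I+M(\xi)\int_0^te^{s\mu(\xi)}ds$, so that $e^{t(\pm M-\mu_*)}\to Q_\pm$ in norm as $t\to\infty$. As $\fg_\CC$ is invariant under $\exp(t\operatorname{ad}_M)$,
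\[
2\mu_*\,Q_+SQ_-=\lim_{t\to\infty}e^{-2\mu_*t}\,e^{tM}[M,S]e^{-tM}\in\fg_\CC.
\]
Let $\xi_0$ be a maximiser of $\mu$ of largest length, and take $S$ of degree $2\xi_0$. Then $Q_+SQ_-$ vanishes on $V_\zeta$ unless both $-\zeta$ and $\zeta+2\xi_0$ are maximisers. Their midpoint is $\xi_0$, so by strict convexity of the ball $\zeta=-\xi_0$. The matrices $Q_\pm(\pm\xi_0)$ have rank one, and by \eqref{eq:entries}--\eqref{eq:cubic} we can choose $\alpha$ so that the product is not zero. We have found nonzero real $p,q\perp\xi_0$ with
\[
\sE_0\coloneqq\sE(p,\xi_0;q,-\xi_0)\in\fg_\CC.
\]

\emph{Step 3: generic wavevectors.}
Call $\eta\in\Z_0^d$ \emph{generic} if it is neither parallel nor orthogonal to $\xi_0$. There are infinitely many such vectors, and $-\eta$ is generic with $\eta$. If $\eta$ is generic and $S$ has degree $\eta-\xi_0$, then
\[
[S,\sE_0]=i\sE(w_\alpha,\eta;q,-\xi_0)+i\sE(p,\xi_0;v_\alpha,-\eta),
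\]
where $w_\alpha=P_\eta\alpha(\cdot,\eta,p)$ and $v_\alpha=P_\eta\alpha(\cdot,\xi_0,q)$. The map $\alpha\mapsto(w_\alpha,v_\alpha)$ is onto $\eta^\perp\times\eta^\perp$. Otherwise, by \eqref{eq:cubic}, there would be $w,v\perp\eta$, not both zero, with
\[
(z\cdot w)(z\cdot\eta)(z\cdot p)=(z\cdot v)(z\cdot\xi_0)(z\cdot q)\qquad\text{for all }z\in\R^d.
\]
Then both $w$ and $v$ are nonzero, and by unique factorisation $\xi_0$ is parallel to one of $w,\eta,p$. The first two cases contradict genericity, and the third contradicts $p\perp\xi_0$. Consequently
\[
X=\sE(w,\eta;q,-\xi_0),\qquad Y=\sE(p,\xi_0;v,\eta')
\]
belong to $\fg_\CC$ for all generic $\eta,\eta'$ and all $w\perp\eta$, $v\perp\eta'$. If $\eta\neq\eta'$ then $XY=YX=0$, so $[X,[S,Y]]=XSY+YSX$. The last term is a multiple of $\sE_0$. For a suitable $S$ of degree $-2\xi_0$, the first is a nonzero multiple of $\sE(w,\eta;v,\eta')$. The latter is thus in $\fg_\CC$ for all generic $\eta\neq\eta'$.

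\emph{Step 4: all wavevectors.}
Given $\xi\in\Z_0^d$, take distinct generic $\eta,\eta',\eta''$ different from $\xi$, and real unit vectors $v,v',v''$ orthogonal to them, respectively. Let $X=\sE(v,\eta;v',\eta')$ and $Y=\sE(v',\eta';v'',\eta'')$, so that $XY=\sE(v,\eta;v'',\eta'')$ and $YX=0$. If $S$ has degree $\xi-\eta$ or $\eta''-\xi$, then $XSY=YSX=0$, and
\[
[[S,X],Y]=SXY,\qquad[X,[Y,S]]=XYS.
\]
We use the first identity with the first degree, and the second with the second. By \eqref{eq:onto}, $\sE(w,\xi;v'',\eta'')$ and $\sE(v,\eta;w,\xi)$ lie in $\fg_\CC$ for every $w\perp\xi$. Finally, for arbitrary $\xi,\xi'$ and generic $\eta\notin\{\xi,\xi'\}$,
\[
[\sE(w,\xi;v,\eta),\sE(v,\eta;w',\xi')]=\sE(w,\xi;w',\xi')-\delta_{\xi\xi'}(w\cdot w')\,\sE(v,\eta;v,\eta).
\]
After averaging over $n$ different values of $\eta$, the last term has norm $O(1/n)$. Since $\fg_\CC$ is closed, the proof is complete.
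\end{proof}

\subsection{Nonlinear maps}
By Proposition \ref{prop:matrices} and Lemma \ref{lem:rules}\,\emph{ii}), the following deformations are attainable on every compact set:
\begin{itemize}
\item the \emph{shear} $u+\theta Xu=e^{\theta X}u$, for a finite matrix $X$ with $X^2=0$;
\item the \emph{erasure} $u-\theta Pu$, for an $H$-orthogonal projector $P$ on a finite-dimensional subspace of $\cP$, as the limit of $e^{-\theta tP}u$ when $t\to\infty$;
\item the \emph{truncation} $u-\theta(u-\Pi_Nu)$, as the limit of erasures with $P=\Pi_{N'}-\Pi_N$ when $N'\to\infty$.
\end{itemize}

\begin{lem} \label{lem:polynomials}
Let $p:E_N\to\R$ be a polynomial, and let $e\in\cP$ satisfy $\Pi_Ne=0$. Then $u+\theta p(\Pi_Nu)e$ is attainable on every compact subset of every $E_{N'}$.
\end{lem}
\begin{proof}
Let $\mathscr{A}$ be the set of polynomials for which this holds for all $e$. It contains constants (translations) and linear functions (shears), and it is stable under multiplication by scalars. It is stable under sums: add $pe/n$ and $qe/n$ alternately, $n$ times each, and let $n\to\infty$. By polarisation it remains to show that $p\in\mathscr{A}$ implies $p^2\in\mathscr{A}$.

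Let $K\subset E_{N'}$ be compact, with $N'\geq N$ and $e\in E_{N'}$. Take an integer $n>2N'$ and $y=(\cos2nx_2,\cos nx_1)$, with zero third component if $d=3$. The planar curl of $(y\cdot\nabla)y$ is $3n^2\cos nx_1\cos2nx_2$. Hence $b(y,y)$ is nonzero, and its wavevectors are $(\pm n,\pm2n)$. These have length larger than $2N'$, and lie at distance larger than $N'$ from the wavevectors of $y$. With $z=b(y,y)/\|b(y,y)\|_H^2$ we thus have
\begin{align} \label{eq:gate}
\langle u+sy,z\rangle=0,\qquad\langle\cN(u+sy),z\rangle=s^2,\qquad u\in E_{N'},\ s\in\R.
\end{align}
Fix $\delta>0$, write $p$ for $p(\Pi_Nu)$, and let $K'=\{u+\delta py:u\in K\}$. Denote by $\varphi_t$ the flow of the uncontrolled equation. As $\tau\to0$, by (S1) and \eqref{eq:gate} we have, uniformly in $v\in K'$,
\[
\sup_{t\leq\tau}\|\varphi_t(v)-v\|\to0,\qquad\frac1\tau\langle\varphi_\tau(v),z\rangle=\frac1\tau\int_0^\tau\langle\cN(\varphi_t(v)),z\rangle dt\to\delta^2p^2.
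\]
Let the fluid evolve freely for a time $\tau$, and then apply to the compact set $\varphi_\tau(K')$ the shear with $X=(\delta^2\tau)^{-1}\langle\cdot,z\rangle e$. This shows that $v+\theta p^2e$ is attainable on $K'$. Since $p\in\mathscr{A}$ and the component $\Pi_Nu$ never changes, the broken line
\[
u\ \longrightarrow\ u+\delta py\ \longrightarrow\ u+\delta py+p^2e\ \longrightarrow\ u+p^2e
\]
is attainable on $K$. It remains to let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:control}]
Assume first that $K\subset E_N$ and $F(u)=u+\sum_ip_i(u)e^i$, where the $p_i$ are polynomials and the $e^i$ form a basis of $E_N$. Choose $H$-orthonormal $\tilde e^i\in\cP$ with $\Pi_N\tilde e^i=0$. Add the terms $\delta p_i(u)\tilde e^i$ one after the other by Lemma \ref{lem:polynomials}, apply the shear with $X=\delta^{-1}\sum_i\langle\cdot,\tilde e^i\rangle e^i$, and erase the span of the $\tilde e^i$. The resulting path ends at $F(u)$ and stays within $O(\delta)$ of the segment from $u$ to $F(u)$. So the theorem holds in this case.

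In general, extend $F$ continuously to $H^4$ by Dugundji's theorem. Then $\Pi_Nu\to u$ and $\Pi_NF(\Pi_Nu)\to F(u)$ uniformly on $K$. On $\Pi_NK$, the map $\Pi_NF$ is a uniform limit of polynomial maps. We concatenate the truncation with the deformation constructed above and conclude by Lemma \ref{lem:rules}\,\emph{ii}).
\end{proof}

\section{Reynolds stresses of the small scales} \label{sec:stress}

We now replace controls with noise. Fix $h\in(0,T]$, and put $t_*=h/2$ and $I=[t_*,T]$. A smooth function of time is called \emph{$h$-pulsed} if it is $h$-periodic and its support is contained in $(h/2,h)+h\Z$.

\subsection{An endpoint stability estimate}
Let $\cX^s$ be the space of fields on $I\times\mathbb{T}^d$ with time-continuous Fourier coefficients and
\[
\|u\|_s=\sum_{\xi\in\Z^d}(1+|\xi|)^s\sup_{t\in I}|\hat u(t,\xi)|<\infty.
\]
The space $\cX^0$ is an algebra of continuous functions, and $\sup_{t\in I}\|u_t\|_\BB\lesssim\|u\|_{-\beta}$ by \eqref{eq:B}. For divergence-free $z,r$ define
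\[
(\cD F)_t=\int_{t_*}^te^{(t-s)A}F_s\,ds,\qquad L_zr=\cD\big(b(z,r)+b(r,z)\big)=-\cD\Pi\dv(z\otimes r+r\otimes z).
\]
The operator $\cD\Pi\dv$ is bounded from $\cX^s$ to $\cX^{s+1}$.

\begin{lem} \label{lem:stability}
We have $\|L_zr\|_{1/2}\lesssim\|z\|_{-1/2}\|r\|_{1/2}$. Moreover, for every $R$ there are $\delta,C>0$ with the following property. Let $\|z\|_{-1/2}\leq R$, $\|\tilde U\|_{1/2}\leq R$, $\Xi\in\cX^{1/2}$, and suppose that the residual $\varrho=\Xi+L_z\tilde U+\cD b(\tilde U,\tilde U)-\tilde U$ satisfies $\|\varrho\|_{1/2}\leq\delta$. Then the equation
\begin{align} \label{eq:mild}
U=\Xi+L_zU+\cD b(U,U)
\end{align}
has a solution with $\|U-\tilde U\|_{1/2}\leq C\|\varrho\|_{1/2}$.
\end{lem}
\begin{proof}
For $\Lambda\geq1$ consider the equivalent norm $|r|_\Lambda=\sum_\xi(\Lambda+|\xi|)^{1/2}r_\xi$ on $\cX^{1/2}$, where $r_\xi=\sup_te^{-\Lambda^2t}|\hat r(t,\xi)|$. Then
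\[
(L_zr)_\eta\leq\frac{2|\eta|}{\Lambda^2+\nu|\eta|^2}\sum_{\zeta+\xi=\eta}\sup_t|\hat z(t,\zeta)|\,r_\xi\lesssim\frac1{\Lambda+|\eta|}\sum_{\zeta+\xi=\eta}\sup_t|\hat z(t,\zeta)|\,r_\xi.
\]
When $\zeta+\xi=\eta$ we have $\Lambda(1+|\zeta|)\leq(\Lambda+|\eta|)(\Lambda+|\xi|)$. Hence
\[
|L_zr|_\Lambda\leq C_\nu\,\Lambda^{-1/2}\,\|z\|_{-1/2}\,|r|_\Lambda,
\]
which proves the first claim. The difference $r=U-\tilde U$ has to solve $r=\varrho+L_{z+\tilde U}r+\frac12L_rr$. Fix $\Lambda=\Lambda(R)$ such that the linear term has norm at most $1/4$. If $\delta$ is small, the right-hand side is a contraction of the ball $|r|_\Lambda\leq2|\varrho|_\Lambda$.
\end{proof}

\subsection{From linear stresses to forces}
\begin{lem} \label{lem:span}
The space of constant tensors $\alpha_{ijl}$ symmetric in $i,j$ is spanned by the tensors $a\otimes a\otimes k$, with $k\in\Z_0^d$ and $a\perp k$, together with the tensors $Id\otimes\sigma$, $\sigma\in\R^d$.
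\end{lem}
\begin{proof}
Let $\gamma$ be an element of this space orthogonal to all of them, and put $q_l(a)=\sum_{i,j}\gamma_{ijl}a_ia_j$. By homogeneity and density, $q(a)\cdot k=0$ for all real $k\perp a$. Thus $a_iq_l(a)=a_lq_i(a)$, so $a_1$ divides $q_1$, and $q(a)=(\lambda\cdot a)a$ for some $\lambda\in\R^d$. Orthogonality to $Id\otimes\sigma$ means $\Delta_aq=0$, whereas $\Delta_aq=2\lambda$. Hence $\gamma=0$.
\end{proof}

\begin{prop} \label{prop:AKA}
Let $(\alpha,f)$ be an $h$-pulsed control, $g$ a noise, and $\cW$ a compact set of paths. Let $\mathcal{V}$ be a family of solutions of \eqref{eq:controlled} on $I$, with $w\in\cW$, bounded in $C(I,H^4)$. For every $\epsilon>0$ there is an $h$-pulsed control of the form $(0,F)$ such that, for every $V\in\mathcal{V}$, the solution $V'$ with this control, the same $g,w$ and the same value at $t_*$ exists on $I$, and
\[
\|V'-V\|_{-\beta}\leq\epsilon,\qquad\sup_{V\in\mathcal{V}}\|V'\|_{1/2}<\infty.
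\]
\end{prop}
\begin{proof}
\emph{Step 1: the waves.}
We expand $\alpha$ according to Lemma \ref{lem:span}. The terms $Id\otimes\sigma$ produce gradients, and do not contribute to $S_\alpha$. Every other coefficient $c(t,x)$ equals $\frac14(\chi+c)^2-\frac14(\chi-c)^2$, where $\chi(t)$ is $h$-pulsed and equal to one on the support of $\alpha$. Replacing each $k$ by a suitable nonzero integer multiple, we may therefore assume that $S_\alpha=S_{\tilde\alpha}$ for a finite sum
\[
\tilde\alpha=\sum_j\frac{c_j(t,x)^2}{2\nu|k_j|^2}\,a_j\otimes a_j\otimes k_j,\qquad a_j\perp k_j,
\]
where the lengths $|k_j|$ are distinct and the $c_j$ are real $h$-pulsed trigonometric polynomials. For large $n\in\N$, let $\omega_j$ be an integer multiple of $2\pi/h$ closest to $\nu n^2|k_j|^2$, and set
\[
\vartheta_j=nk_j\cdot x+\omega_jt,\qquad z=n^{1/2}\sum_j\Pi(c_ja_j\cos\vartheta_j),\qquad F=f+\partial_tz-\cN(z).
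\]
Both $z$ and $F$ are $h$-pulsed. The field $z$ has a bounded number of Fourier modes, all of wavenumber comparable to $n$. Hence $\|z\|_{-1/2}\lesssim1$ and $\|z\|_{-\beta}\to0$ as $n\to\infty$.

\emph{Step 2: their response.}
We claim that, uniformly for divergence-free $U$ in compact subsets of $\cX^{1/2}$,
\begin{align} \label{eq:response}
\|L_zU\|_0\to0,\qquad\|L_zL_zU-\cD S_\alpha U\|_{1/2}\to0.
\end{align}
The operators $L_z$ are uniformly bounded on $\cX^{1/2}$ by Lemma \ref{lem:stability}. It is thus enough to take a fixed $U$ with finitely many Fourier modes. In the following formulas, errors are measured in $\cX^0$. Since $a_j\perp k_j$, we have $P_{\pm nk_j+\xi}\,a_j=a_j+O(1/n)$ for fixed $\xi$. Therefore $z=n^{1/2}\sum_jc_ja_j\cos\vartheta_j+O(n^{-1/2})$ and
\[
b(z,U)+b(U,z)=n^{3/2}\sum_j(k_j\cdot U)\,c_ja_j\sin\vartheta_j+O(n^{1/2}),
\]
where all wavevectors are of the form $\pm nk_j+O(1)$. If $\phi$ is continuous on $I$ and $\phi(t_*)=0$, then as $\lambda\to\infty$, uniformly in $t\in I$ and $\omega\in\R$,
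\[
\int_{t_*}^te^{-\lambda(t-s)}e^{i\omega s}\phi(s)\,ds=\frac{e^{i\omega t}\phi(t)}{\lambda+i\omega}+o(\lambda^{-1}).
\]
We apply this with $\omega=\pm\omega_j$ and $\lambda=\nu n^2|k_j|^2(1+O(1/n))$, and obtain
\[
L_zU=n^{-1/2}\sum_j\frac{(k_j\cdot U)\,c_j}{2\nu|k_j|^2}\,a_j\,(\sin\vartheta_j-\cos\vartheta_j)+o(n^{-1/2}).
\]
This gives the first limit. Multiplying by $z$, and recalling that the $|k_j|$ are distinct,
\[
z\otimes L_zU+L_zU\otimes z=-\sum_j\frac{c_j^2\,(k_j\cdot U)}{2\nu|k_j|^2}\,a_j\otimes a_j+\mathcal{R}+o(1),
\]
where $\mathcal{R}$ is bounded in $\cX^0$ and has wavenumbers $\gtrsim n$. Now apply $-\cD\Pi\dv$. The first term gives $\cD S_\alpha U$, the second is $O(n^{-1/2})$ in $\cX^{1/2}$, and the third tends to zero. This proves \eqref{eq:response}.

\emph{Step 3: conclusion.}
For $V\in\mathcal{V}$ we have $|\hat V(t,\xi)|\lesssim|\xi|^{-4}$, and each Fourier coefficient is equicontinuous by \eqref{eq:controlled}. As $4-1/2>d$, the family $\mathcal{V}$ is relatively compact in $\cX^{1/2}$. Write
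\[
V=\Xi+\cD S_\alpha V+\cD b(V,V),
\]
where $\Xi$ collects the contributions of $V_{t_*}$, $f$ and $g$. By the choice of $F$, and since $z_{t_*}=0$, the field $V'=z+U$ is a mild solution with control $(0,F)$ exactly when $U$ solves \eqref{eq:mild}. The field $\tilde U=V+L_zV$ is bounded in $\cX^{1/2}$, and its residual is
\[
\varrho=\big(L_zL_zV-\cD S_\alpha V\big)+\cD\big(b(\tilde U,\tilde U)-b(V,V)\big).
\]
By \eqref{eq:response}, $\|\varrho\|_{1/2}\to0$ uniformly on $\mathcal{V}$. Lemma \ref{lem:stability} and (S3) provide $V'$, and $V'-V=z+L_zV+(U-\tilde U)\to0$ in $\cX^{-\beta}$. It remains to fix $n$ large.
\end{proof}

\subsection{From forces to noise}
\begin{prop} \label{prop:noise}
Let $(0,F)$ be an $h$-pulsed control, $g$ a noise, and $R,N,\epsilon>0$. There are an $h$-pulsed noise coefficient $g_*$, supported above $N$, and an event $\Omega_*$ with $\PP(\Omega_*)\geq1-\epsilon$, on which the following holds. Let $V'$ be any solution of \eqref{eq:controlled} on $I$ with control $(0,F)$, $w=(W^1,\dots,W^m)$ and $\|V'\|_{1/2}\leq R$. Then the solution $u$ of \eqref{eq:NS} with noise $(g_1+g_*,g_2,\dots,g_m)$ and $u_{t_*}=V'_{t_*}$ exists on $I$, and $\|u-V'\|_{-1/2}\leq\epsilon$.
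\end{prop}
\begin{proof}
\emph{Step 1: the noise.}
The force $F$ is a finite sum of terms $\mathrm{Re}(\phi(t)e_\xi)v$, with $v\in\Z^d$, $v\perp\xi$ and $\phi$ complex and $h$-pulsed. For such a term put $a=\xi+v$ and $c=\chi+i|\xi|^{-2}\phi e_\xi$, where $\chi(t)$ is real, $h$-pulsed and equal to one on the support of $\phi$. Up to a function of time only, $\frac12|c|^2$ equals $\mathrm{Re}(i|\xi|^{-2}\phi e_\xi)$. Since $a\cdot\xi=|\xi|^2$ and $P_\xi a=v$, we get $-\Pi\dv(\frac12|c|^2a\otimes a)=\mathrm{Re}(\phi e_\xi)v$. Summing,
\begin{align} \label{eq:F}
F=-\Pi\dv\sum_j\tfrac12|c_j|^2\,a_j\otimes a_j,\qquad a_j\in\Z^d.
\end{align}
Choose $k_j\in\Z_0^d$ orthogonal to $a_j$, with distinct lengths, and define for large $n\in\N$
\[
g_*=\sqrt{2\nu}\,n\sum_j|k_j|\,\Pi\big(a_j\,\mathrm{Re}(c_je_{nk_j})\big),\qquad z_t=\int_{t_*}^te^{(t-s)A}g_*(s)\,dW^1_s.
\]

\emph{Step 2: size of $z$.}
The field $z$ has a bounded number of Fourier modes $\zeta=\pm nk_j+O(1)$. For each of them let $\lambda=\nu|\zeta|^2$ and $M_t=\int_{t_*}^t\hat g_*(s,\zeta)dW_s^1$. Integration by parts gives
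\[
\hat z(t,\zeta)=e^{-\lambda(t-t_*)}M_t+\lambda\int_{t_*}^te^{-\lambda(t-s)}(M_t-M_s)\,ds.
\]
The $C^{7/16}$ norm of $M$ is at most a constant times $n\|W^1\|_{C^{7/16}}$. Hence, almost surely,
\begin{align} \label{eq:size}
\|z\|_0=O(n\cdot n^{-7/8})=O(n^{1/8}),\qquad\|z\|_{-1/2}=O(n^{-3/8}).
\end{align}

\emph{Step 3: its Reynolds stress.}
We claim that $\cD b(z,z)\to\cD F$ in $\cX^{1/2}$, in probability. By \eqref{eq:size}, the part of $z\otimes z$ with wavenumbers $\gtrsim n$ contributes $O(n^{1/4-1/2})$. The rest comes from the finitely many pairs $\zeta=\pm nk_j+\xi$, $\zeta'=\mp nk_j+\xi'$ with $\xi,\xi'$ fixed. For these, It\=o's formula gives
\begin{align*}
\nu(|\zeta|^2+|\zeta'|^2)\int_{t_*}^t\hat z(\zeta)\otimes\hat z(\zeta')\,ds
&=\int_{t_*}^t\hat g_*(\zeta)\otimes\hat g_*(\zeta')\,ds-\hat z(t,\zeta)\otimes\hat z(t,\zeta')\\
&\quad+\int_{t_*}^t\big(\hat z(\zeta)\otimes\hat g_*(\zeta')+\hat g_*(\zeta)\otimes\hat z(\zeta')\big)dW^1_s.
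\end{align*}
The second term on the right is $O(n^{1/4})$. Since $\mathbb{E}|\hat z|^2\lesssim1$, the supremum in time of the third is $O(n)$ in $L^2(\Omega)$. Divide by $\nu(|\zeta|^2+|\zeta'|^2)=2\nu n^2|k_j|^2+O(n)$ and sum over the pairs. For each fixed wavevector, the time primitive of the Fourier coefficient of $z\otimes z$ converges, uniformly on $I$ and in probability, to that of $\sum_j\frac12|c_j|^2a_j\otimes a_j$. The claim follows from \eqref{eq:F} after an integration by parts in $\cD$.

\emph{Step 4: conclusion.}
Write $V'=\Xi'+\cD F+\cD b(V',V')$. The field $u=z+U$ is a mild solution of \eqref{eq:NS} exactly when $U$ solves \eqref{eq:mild} with $\Xi=\Xi'+\cD b(z,z)$. The residual of $\tilde U=V'$ is $\cD b(z,z)-\cD F+L_zV'$, and its norm is at most
\[
\|\cD b(z,z)-\cD F\|_{1/2}+CR\|z\|_{-1/2}.
\]
This bound does not depend on $V'$, and tends to zero in probability. We conclude by Lemma \ref{lem:stability}, (S3) and \eqref{eq:size}, fixing $n$ large.
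\end{proof}

\section{Convergence to transport noise and to other models} \label{sec:conv}

We can now state the main result.
\begin{thm} \label{thm:main}
Let $\beta>1/2$, let $\BB$ be $H^{-\beta}$ or $\cC^{-\beta}$, and let $\{U(u_0)\}_{u_0\in K}$ be a model in the sense of Definition \ref{def:model}. For every $\epsilon>0$ and $N\in\N$ there is a noise $g$, supported above $N$ and periodic in time with period less than $\epsilon$, such that the solutions $u(u_0)$ of \eqref{eq:NS} satisfy
\[
\sup_{u_0\in K}\PP\Big(\sup_{t\in[0,T]}\|u_t(u_0)-U_t(u_0)\|_\BB>\epsilon\Big)\leq\epsilon.
\]
\end{thm}
By our convention, the event in the statement includes $\{\tau_*\leq T\}$. We first follow the model with the controlled equation, path by path, and then remove the control by the results of Section \ref{sec:stress}.

\subsection{Tracking a model}
\begin{prop} \label{prop:tracking}
Let $K,\epsilon,y,\Psi$ be as in Lemma \ref{lem:reduction}, let $\cW\subset C([0,T],\R^m)$ be a compact set of paths starting from zero, and let $N\in\N$. There are $h\in(0,\epsilon)$, an $h$-pulsed control, and an $h$-periodic noise supported above $N$, such that for all $u_0\in K$ and $w\in\cW$ the solution of \eqref{eq:controlled} with $V_0=u_0$ exists on $[0,T]$ and
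\[
\sup_{t\leq T}\|V_t-\Psi(y_t)\|_\BB\leq2\epsilon.
\]
Moreover these solutions are bounded in $C([h/2,T],H^4)$.
\end{prop}
\begin{proof}
\emph{Step 1: the memory.}
The paths $y$ with $(u_0,w)\in K\times\cW$ are bounded and equicontinuous. Let $\mathcal{Y}\subset\R^D$ be a closed ball containing the unit neighbourhood of their values. For $n\geq\max\{N,N_0\}$, let $\iota:\R^D\to\cP$ send the canonical basis to $H$-orthonormal real Fourier modes of wavenumber larger than $n$, and let $\iota^*$ be its adjoint. Then
\begin{align} \label{eq:iota}
\delta_n\coloneqq\sup_{y\in\mathcal{Y}}\|\iota y\|_\BB+\sup_{u_0\in K}|\iota^*u_0|\to0\qquad\text{as }n\to\infty.
\end{align}
Put $\Gamma(y)=\Psi(y)+\iota y$, so that $\iota^*\Gamma(y)=y$. Let $\kappa:\R^D\to[0,1]$ be continuous, equal to one where the first coordinate is at most $1/3$, and to zero where it is at least $2/3$. For $h>0$ with $T/h\in\N$ define the continuous map
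\[
Y(v)=\iota^*v+h\big(\Theta(\iota^*v)-\iota^*\cN(v)\big)+\kappa(\iota^*v)\,\ell(v),\qquad v\in H^4.
\]
The last term loads the initial datum when the memory is empty. We shall take first $n$ large and then $h$ small. The symbols $o(1)$ and $o(h)$ refer to $h\to0$ with $n$ fixed, and are uniform in $u_0$, $w$ and time.

\emph{Step 2: control and noise.}
Let $t_i=ih$, and let $\varpi$ be a common modulus of continuity of $\cW$. The noise term in \eqref{eq:controlled} will be $\zeta(t)\,\iota J\,dw_t$, where $\zeta$ is smooth and $h$-periodic, and in each period rises monotonically from $0$ to $1$ and returns monotonically to $0$. For any such $\zeta$, integration by parts gives $|\int_{t_i}^t\zeta\,dw|\leq3\varpi(h)$ on $[t_i,t_{i+1}]$.

Let $R$ exceed by one the $H^1$ norms on $K\cup\Gamma(\mathcal{Y})$. By (S2), for small $h$ there is a compact set $K_h\subset H^4$, independent of $\zeta$, $i$ and $w$, with this property: every solution with zero control and $\|V_{t_i}\|_{H^1}\leq R$ takes values in $K_h$ on $[t_i+h/2,t_{i+1}]$.

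Choose $\epsilon_h\leq h^2$ with $\varpi(2\epsilon_h)\leq h^2$. Theorem \ref{thm:control}, applied to $K_h$ and $\Gamma\circ Y$, gives a control with accuracy $\epsilon_h$ and duration $\tau<\epsilon_h$. We place a copy of it in each interval $(t_i-\tau,t_i)$, obtaining an $h$-pulsed control. Finally we take $\zeta=1$ on $[\tau,h-2\tau]$ and $\zeta=0$ on $[h-\tau,h]$. Then the noise is off while the control acts, and
\begin{align} \label{eq:increment}
\int_{t_i}^{t_{i+1}}\zeta\,dw=w_{t_{i+1}}-w_{t_i}+O(h^2).
\end{align}

\emph{Step 3: the recursion.}
For $i\geq1$ put $v_i=V_{t_i-\tau}$ and $\bar y_i=Y(v_i)$. If $\|V_{t_{i-1}}\|_{H^1}\leq R$, then $v_i\in K_h$, the solution exists up to $t_i$, and
\begin{align} \label{eq:reset}
\|V_{t_i}-\Gamma(\bar y_i)\|_{H^4}\leq h^2.
\end{align}
If moreover $|\bar y_i-y_{t_i}|\leq1/4$, then $\bar y_i\in\mathcal{Y}$ and $\|V_{t_i}\|_{H^1}\leq R$, so the next period can be run. We show by induction that this is always the case.

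On $[t_i,t_{i+1}-\tau]$, $V$ is bounded in $H^1$ by (S2), and $\cN(V)$ is bounded in $H^{-1}$. Thus $V_t-V_{t_i}=o(1)$ in $H^{-1}$, hence in $H$ and, by \eqref{eq:B}, in $\BB$. The map $\iota^*\cN$ is Lipschitz on bounded subsets of $H$. So the equation and \eqref{eq:increment} give
\[
\iota^*v_{i+1}=\iota^*V_{t_i}+h\,\iota^*\cN(v_{i+1})+J(w_{t_{i+1}}-w_{t_i})+o(h).
\]
For $i=0$ and $n$ large we get $\kappa(\iota^*v_1)=1$ from \eqref{eq:iota}. Therefore $\bar y_1=\iota^*u_0+\ell(u_0)+o(1)$, and $|\bar y_1-y_{t_1}|\leq\delta_n+o(1)$. For $i\geq1$, by \eqref{eq:reset} we have $\iota^*V_{t_i}=\bar y_i+O(h^2)$. The first coordinate of $y$ is $1$, so the induction hypothesis implies $\kappa(\iota^*v_{i+1})=0$. Consequently
\[
\bar y_{i+1}=\bar y_i+h\,\Theta(\bar y_i)+J(w_{t_{i+1}}-w_{t_i})+o(h).
\]
By \eqref{eq:ode} and equicontinuity, $y_{t_i}$ satisfies the same recursion. The discrete Gronwall lemma gives
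\begin{align} \label{eq:gronwall}
|\bar y_{i+1}-y_{t_{i+1}}|\leq C\delta_n+o(1),
\end{align}
where $C$ depends only on $T$ and on the Lipschitz constant of $\Theta$ on $\mathcal{Y}$. For $n$ large and $h$ small this is at most $1/4$, which closes the induction.

\emph{Step 4: conclusion.}
On $[0,t_1-\tau]$ we have $\|V_t-\Psi(y_t)\|_\BB\leq\|u_0-\Psi(\ell(u_0))\|_\BB+o(1)\leq\epsilon+o(1)$. By \eqref{eq:iota}, \eqref{eq:gronwall} and the uniform continuity of $\Psi$ on $\mathcal{Y}$, for $n$ large and $h$ small we have $\|\Gamma(\bar y_i)-\Psi(y_{t_i})\|_\BB\leq\epsilon$ for all $i\geq1$. With \eqref{eq:reset}, this gives the bound $\epsilon+o(1)$ on every $[t_i,t_{i+1}-\tau]$. On $[t_i-\tau,t_i]$ the solution stays within $h^2$ in $H^4$ of the segment from $v_i$ to $\Gamma(\bar y_i)$, so the same bound holds by convexity. These segments lie in a bounded subset of $H^4$, and the last assertion follows from (S2).
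\end{proof}

\subsection{Removing the control}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\epsilon\in(0,1)$, and take $y,\Psi$ from Lemma \ref{lem:reduction}, with $m\geq1$. Choose a compact set $\cW$ containing $(W^1,\dots,W^m)$ with probability at least $1-\epsilon$. Proposition \ref{prop:tracking} gives $h$, a control, a noise $g$ and solutions $V$. We apply to them Proposition \ref{prop:AKA}, which gives $F$ and solutions $V'$. Then we apply Proposition \ref{prop:noise}, with $R=\sup\|V'\|_{1/2}$.

The noise $(g_1+g_*,g_2,\dots,g_m)$ is $h$-periodic and supported above $N$. On $[0,h/2]$ the control and $g_*$ vanish, so there $u=V$. On the event $\Omega_*\cap\{(W^1,\dots,W^m)\in\cW\}$ we therefore have, for all $u_0\in K$ simultaneously,
\[
\sup_{t\leq T}\|u_t-\Psi(y_t)\|_\BB\leq2\epsilon+C\|V'-V\|_{-\beta}+C\|u-V'\|_{-1/2}\leq(2+2C)\epsilon,
\]
where $C$ depends only on $\BB$. By Lemma \ref{lem:reduction}, $\sup_t\|u_t-U_t\|_\BB\leq(3+2C)\epsilon$ with probability at least $1-3\epsilon$, for each $u_0\in K$. As $\epsilon$ is arbitrary, the theorem follows.
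\end{proof}

\subsection{Transport noise and It\=o-Stokes drift}
We assume
\begin{align} \label{eq:sigma}
\sigma_k\in H,\qquad\sum_{k\geq1}\|\sigma_k\|_{W^{1,\infty}}^2<\infty,\qquad r\in H\cap L^\infty.
\end{align}
The coefficients found in \cite[Theorem 5.1]{DePa22}, namely $r=\int(-C)^{-1}b(w,w)d\mu(w)$ and the images $\sigma_k$ of an orthonormal basis under $(-C)^{-1}Q^{1/2}$, satisfy \eqref{eq:sigma} under the hypotheses of that paper. A \emph{weak martingale solution} of \eqref{eq:transport} is a pair $(u,W)$ on some filtered probability space, with $W$ a sequence of independent Brownian motions and $u$ adapted, with paths in $L^2([0,T],H^1)$ and weakly continuous in $H$, such that the It\=o form of \eqref{eq:transport} holds against smooth divergence-free fields.

\begin{thm} \label{thm:transport}
Assume \eqref{eq:sigma}. There are noises $g^n$, supported above $n$ and with period less than $1/n$, such that for every $u_0\in H^1$ and every $\beta>1/2$ the following holds. The solution $u^n$ of \eqref{eq:NS} with noise $g^n$ exists on $[0,T]$ with probability tending to one; set $u^n\equiv u_0$ on the complementary event. Then the laws of $(u^n,W)$ are tight on $C([0,T],H^{-\beta})\times C([0,T],\R^\N)$, and every accumulation point is a weak martingale solution of \eqref{eq:transport} with datum $u_0$. If $d=2$, then $u^n$ converges in probability to the unique solution of \eqref{eq:transport} driven by $W$.
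\end{thm}
\begin{proof}
Let $U^n$ solve, with $U_0^n=\Pi_nu_0$, the Galerkin system
\begin{align} \label{eq:galerkin}
dU^n=\Pi_n\big(\cN(U^n)+b(r,U^n)\big)dt+\sum_{k\leq n}\Pi_nb(\sigma_k,U^n)\circ dW^k.
\end{align}
This is an equation on $E_n$ with smooth coefficients, and almost surely
\begin{align} \label{eq:energy}
\|U_t^n\|_H^2+2\nu\int_0^t\|U_s^n\|_{H^1}^2ds=\|\Pi_nu_0\|_H^2.
\end{align}
Hence $U^n$ is global and depends continuously on $\Pi_nu_0$ in probability. So $U^n+u_0-\Pi_nu_0$ is a model on the closed ball of radius $n$ of $H^1$, for $\BB=H^{-1/2-1/n}$. Let $g^n$ be given by Theorem \ref{thm:main} with $\epsilon=1/n$ and $N=n$. For every $u_0\in H^1$ and $\beta>1/2$ we obtain $\PP(\tau_*>T)\to1$ and
\begin{align} \label{eq:close}
\sup_{t\leq T}\|u_t^n-U_t^n\|_{H^{-\beta}}\to0\qquad\text{in probability}.
\end{align}
The remaining assertions hold for $U^n$ by Lemma \ref{lem:galerkin}, and pass to $u^n$ by \eqref{eq:close}.
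\end{proof}

\begin{rmk}
The form of \eqref{eq:galerkin} plays no role in \eqref{eq:close}. Any sequence of non-explosive It\=o equations on $E_n$ with locally Lipschitz coefficients can be used. Examples are the Galerkin schemes for Lie transport noise, for the Smagorinsky model, and for the Navier-Stokes equations with any other viscosity $\nu'\geq0$.
\end{rmk}

\section{Rigidity below the threshold} \label{sec:rigidity}

The waves of Proposition \ref{prop:AKA} are bounded in $\cC^{-1/2}$ and in no better H\"older space. We show that weaker fluctuations cannot produce any feedback on the large scales. The argument consists in subtracting a rough solution from another one, as in \cite{DPDe02}.

\begin{thm} \label{thm:rigidity}
Let $0<\beta<1/2$, let $u_0,u_0'\in H$ be smooth, and let $g^n$ be any sequence of noises. Suppose that the solutions $u^n,u'^n$ of \eqref{eq:NS} with noise $g^n$ and data $u_0,u_0'$ exist on $[0,T]$ with probability tending to one, and converge jointly in law in $C([0,T],\cC^{-\beta})$ to $(U,U')$. Then almost surely there is $t_0>0$ such that $D=U'-U$ belongs to $C([0,t_0],\cC^{1/2})$ and
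\begin{align} \label{eq:difference}
\partial_tD=AD+b(D,D)+b(U,D)+b(D,U)\qquad\text{on }(0,t_0).
\end{align}
In particular $t\mapsto\langle D_t,\varphi\rangle$ is Lipschitz on $[0,t_0]$ for every smooth $\varphi$.
\end{thm}
\begin{proof}
The difference $D^n=u'^n-u^n$ is smooth in space and solves \eqref{eq:difference} with $u^n$ in place of $U$. The noise does not appear in this equation. By Skorokhod's theorem we may thus assume almost sure convergence and argue path by path. For large $n$, $\sup_t\|u_t^n\|_{\cC^{-\beta}}\leq R$ for some finite $R$.

Fix $\gamma\in(1/2,1-\beta)$. We use the product and heat kernel estimates \cite[Chapter 2]{BaChDa11}
\[
\|\phi\psi\|_{B^{-\beta}_{\infty,\infty}}\lesssim\|\phi\|_{B^{-\beta}_{\infty,\infty}}\|\psi\|_{B^{1/2}_{\infty,\infty}},\qquad
\|e^{tA}\Pi\dv G\|_{\cC^\gamma}\lesssim t^{-\frac{1+\beta+\gamma}2}\|G\|_{B^{-\beta}_{\infty,\infty}},
\]
the first of which needs $\beta<1/2$. The continuous function $M_n(t)=\sup_{s\leq t}\|D_s^n\|_{\cC^\gamma}$ then satisfies
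\[
M_n(t)\leq C\|u_0'-u_0\|_{\cC^\gamma}+Ct^{\frac{1-\beta-\gamma}2}\big(R+M_n(t)\big)M_n(t).
\]
By continuity, $M_n(t_0)$ is bounded for some $t_0>0$ independent of $n$. By interpolation $D^n\to D$ in $C([0,t_0],\cC^{1/2})$, and the product estimate allows us to pass to the limit in the equation.
\end{proof}

\begin{rmk}
\emph{i}) Let $U,U'$ solve \eqref{eq:transport} with the same Brownian motions and with smooth data such that $b(\sigma_k,u_0'-u_0)\neq0$ for some $k$. The quadratic variation of $\langle D,\varphi\rangle$ is $\sum_k\int_0^t\langle D_s,b(\sigma_k,\varphi)\rangle^2ds$. For a suitable $\varphi$ it is positive for every $t>0$. Hence $(U,U')$ is not a limit as in Theorem \ref{thm:rigidity}. Neither are two smooth solutions with distinct data and a viscosity $\nu'\neq\nu$, since \eqref{eq:difference} would give $\Delta D=0$.

\emph{ii}) For $\beta>1/2$, Theorem \ref{thm:main} with $K=\{u_0,u_0'\}$ applies to any two adapted processes with continuous paths in $\cC^{-\beta}$ issued from $u_0\neq u_0'$. The pair $(e^{W^1_t}u_0,e^{W^1_t}u_0')$ is a model for every $\beta$, and violates the conclusion of Theorem \ref{thm:rigidity}. Thus Theorem \ref{thm:main} is false for $\BB=\cC^{-\beta}$ whenever $0<\beta<1/2$.
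\end{rmk}

\appendix
\section{Convergence of the Galerkin scheme}

The next statement is classical \cite{FlGa95,MiRo05}. We recall the argument to show that \eqref{eq:sigma} suffices.

\begin{lem} \label{lem:galerkin}
Assume \eqref{eq:sigma}, let $u_0\in H$ and $\beta>0$, and let $U^n$ solve \eqref{eq:galerkin}. The laws of $(U^n,W)$ are tight on $\big(L^2([0,T],H)\cap C([0,T],H^{-\beta})\big)\times C([0,T],\R^\N)$, and every accumulation point is a weak martingale solution of \eqref{eq:transport}. If $d=2$, solutions are pathwise unique and $U^n$ converges in probability.
\end{lem}
\begin{proof}
Tested against a smooth $\varphi$, the It\=o correction in \eqref{eq:galerkin} is
\[
\frac12\sum_{k\leq n}\big\langle U^n,b\big(\sigma_k,\Pi_nb(\sigma_k,\Pi_n\varphi)\big)\big\rangle.
\]
The second entry of the scalar product is bounded in $H$ by $C\|\sigma_k\|^2_{W^{1,\infty}}\|\varphi\|_{H^2}$, and converges in $H$ to $b(\sigma_k,b(\sigma_k,\varphi))$. By \eqref{eq:energy}, the It\=o drift is therefore bounded in $H^{-3}$, and the diffusion coefficients are bounded in $\ell^2(H^{-1})$. It follows that $\mathbb{E}\|U_t^n-U_s^n\|_{H^{-3}}^4\lesssim|t-s|^2$. Together with \eqref{eq:energy} and the compact embeddings of \cite{Si87}, this gives tightness. Strong convergence in $L^2([0,T],H)$ suffices to pass to the limit in the drift, in the quadratic variations and in the covariations with the $W^k$. This identifies the limit as in \cite{FlGa95}.

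If $d=2$, apply It\=o's formula to $\|u-u'\|_H^2$ for two solutions. The martingale term vanishes, and the quadratic variation cancels the It\=o correction. Ladyzhenskaya's inequality leaves $\frac{d}{dt}\|u-u'\|_H^2\lesssim\|u\|_{H^1}^2\|u-u'\|_H^2$, whence uniqueness. Convergence in probability then follows from \cite[Lemma 1.1]{GyKr96}.
\end{proof}

\end{document}
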